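\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[normalem]{ulem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Fit}{Fit}

\title{\textbf{On groups of finite dp-rank: positive laws and the Burnside problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We show that a group of finite dp-rank which satisfies a positive law, for instance a group of finite exponent, has a definable nilpotent normal subgroup whose quotient has finite Morley rank. So the Burnside problem for groups of finite dp-rank is equivalent to the Burnside problem for groups of finite Morley rank. In dp-rank at most $3$, and in distal theories, the quotient is finite. Every dp-minimal group satisfies a positive law, so this extends the virtual nilpotence of dp-minimal groups to all finite ranks. We deduce that every infinite saturated group of finite dp-rank has an infinite definable abelian subgroup. The main tool is a group topology defined from the dp-rank. It also shows that a definably simple group of finite dp-rank either has finite Morley rank or is a non-discrete Hausdorff topological group. \newline

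\noindent\textbf{Notation:} $T$ is a complete NIP theory, $\mathfrak{C}$ is a monster model, and we work in $T^{\mathrm{eq}}$. `Definable' allows parameters, and definable sets are identified with their $\mathfrak{C}$-points. We write $a\equiv_B b$ when $\tp(a/B)=\tp(b/B)$.

In a group, $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$, and longer commutators are left-normed. For subgroups $A,B$, the commutator subgroup is $[A,B]$. For a subset $X$ of a group, $X^m$ is the set of products of $m$ elements of $X$, while $X^{\times m}$ is the Cartesian power. $\Fit(H)$ is the subgroup generated by the nilpotent normal subgroups of $H$.

\section{Introduction}
The structures of finite dp-rank include those of finite Morley rank, the o-minimal structures, $\mathbb{Q}_p$, and the algebraically closed and real closed valued fields. Fields of finite dp-rank have been classified by Johnson \cite{johnson1,johnson6}, and pure abelian groups of finite dp-rank by Halevi and Palac\'in \cite{halevi_palacin}. For non-abelian groups, the general theory has been concentrated in rank one. A dp-minimal group is abelian-by-(finite exponent) \cite{simon_ordered} but need not be abelian-by-finite \cite{simonetta_example}, and it was asked in \cite{chernikov_pillay_simon,kaplan_levi_simon} whether it must be nilpotent-by-finite. Stonestrom \cite{stonestrom} proved this for groups with a distal f-generic type. Building on that, Wagner \cite{wagner} gave a proof of the general case; a joint treatment by Alouf, Stonestrom and Wagner is announced in \cite{stonestrom}. In higher rank there are structure theorems under further hypotheses, such as $\omega$-categoricity \cite{dobrowolski_wagner} or interpretability in certain valued fields \cite{halevi_hasson_peterzil}.

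Virtual nilpotence fails already in rank $2$, as the affine group of an algebraically closed field shows. What sets rank one apart is an identity: by \cite{simon_ordered}, a dp-minimal group satisfies $x^my^m=y^mx^m$ for some $m>0$. This is a `positive law', meaning a non-trivial identity in which no inverses occur. Every nilpotent-by-finite group satisfies a positive law \cite{malcev,neumann_taylor}. So in higher rank the natural question is the converse: is a group of finite dp-rank with a positive law nilpotent-by-finite? For the law $x^e=1$ this is a form of the Burnside problem. To our knowledge it is open even for groups of finite Morley rank, where a positive answer would follow from the Cherlin--Zilber conjecture (see \cite{tent} for the status of that conjecture). We do not settle that case. Our main result is that it is the only obstacle.

\begin{theorem1}
Let $G$ be a group of finite dp-rank satisfying a positive law. Then $\Fit(G)$ is definable and nilpotent, and $G/\Fit(G)$ has finite Morley rank. If $G$ has dp-rank at most $3$, or is interpretable in a distal theory, then $G$ is nilpotent-by-finite.
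\end{theorem1}

This is Theorem \ref{main} together with Corollary \ref{low_rank}. The proof does not use the results of \cite{stonestrom,wagner}, so it also gives a new proof that dp-minimal groups are nilpotent-by-finite. The next two results assume no law. The first extends a basic theorem of Reineke \cite{reineke} on groups of finite Morley rank.

\begin{theorem2}
Every infinite saturated group of finite dp-rank has an infinite definable abelian subgroup.
\end{theorem2}

\begin{theorem3}
Let $G$ be a saturated, non-abelian, definably simple group of finite dp-rank. Then either $G$ has finite Morley rank, or $G$ has a non-discrete Hausdorff group topology in which the identity has a basis of definable neighborhoods. If $G$ is stable then it has finite Morley rank.
\end{theorem3}

These are Theorem \ref{abelian} and Theorem \ref{simple}. The proof of Theorem 1 has three steps. In Section \ref{graded section} we show that locally graded subgroups of $G$ are nilpotent-by-finite; this uses the solution of the restricted Burnside problem and the classification of finite simple groups. What remains is to control the finitely generated perfect subgroups of $G$. In Section \ref{topology section} we put a topology on $G$, and show that it is Hausdorff unless $G$ has an infinite definable normal subgroup of finite Morley rank or a non-trivial finite conjugacy class. In Section \ref{infinitesimal section} we show that in the Hausdorff case no non-trivial finitely generated perfect subgroup lies infinitesimally close to $1$, in analogy with the Zassenhaus neighborhood of a Lie group. Section \ref{law section} combines these steps.

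Several ideas come from earlier work. Broad sets, heavy sets, the infinitesimals and the strategy of Lemma \ref{absorption} are adapted from Johnson's work on fields \cite{johnson1}, where the analogue of Theorem 3 is proved. Here we have to manage without commutativity, a field multiplication, or elimination of $\exists^\infty$. Section \ref{commutator section} is a higher-rank substitute for the theorem, due to Simonetta \cite{simonetta_nilpotent} in the C-minimal case and to Stonestrom \cite{stonestrom} in the distal case, that certain sets of commutators form a chain of subgroups. Proposition \ref{jordan} is a finite and probabilistic version of \cite[Lemma 3.2]{stonestrom}, and the use of coprime actions in Lemma \ref{fitting_index} is similar to that in \cite{khukhro}.

\section{Preliminaries}
\subsection{Groups}
\subsubsection{Positive laws}
Formally, a positive law is an equation $u=v$ between two distinct elements of a free monoid.

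\begin{lemma}\label{no_shift}
Suppose $H$ satisfies a positive law. If $C\leqslant H$ and $a\in H$ satisfy $C^a\leqslant C$, then $C^a=C$.
\end{lemma}
\begin{proof}
It is enough to show that every $g\in H$ lies in $\langle g^{a^i}:i\geqslant 1\rangle$. Cancel the common final segment of $u$ and $v$. If one of them becomes empty, then $H$ has finite exponent and the claim is clear. Otherwise $u$ ends in a variable $x$ and $v$ ends in a different one. Substitute $ag$ for $x$ and $a$ for the other variables, and move all occurrences of $a$ to the left. We get $a^{|u|}wg=a^{|v|}w'$ with $w,w'\in\langle g^{a^i}:i\geqslant 1\rangle$. The case $g=1$ gives $a^{|u|}=a^{|v|}$, so $g=w^{-1}w'$.
\end{proof}

A group is `locally graded' if each of its non-trivial finitely generated subgroups has a proper subgroup of finite index. This is a local property, and it is preserved by subgroups and extensions. Solvable groups, finite groups and linear groups are locally graded, and so is any group whose finitely generated perfect subgroups are all finite. The following is from \cite{burns_medvedev}, which builds on \cite{bmm} and on Zelmanov's work.

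\begin{fact}\label{burns_medvedev}
A locally graded group satisfying a positive law has a nilpotent normal subgroup whose quotient is locally finite of finite exponent.
\end{fact}

We will also use that virtual nilpotence can be checked locally; this is a standard compactness argument.

\begin{fact}\label{local}
A group is nilpotent-by-finite if and only if, for some $b$, each of its finitely generated subgroups has a subgroup of index at most $b$ which is nilpotent of class at most $b$. In particular, a group is nilpotent-by-finite if all its countable subgroups are.
\end{fact}

\subsubsection{Finite groups}
Below, (1) is Zelmanov's theorem \cite{zelmanov}, (2) follows from the classification of finite simple groups, and (3) holds because a maximal abelian normal subgroup of a nilpotent group contains its centralizer. For (4) and (5) see \cite{kurzweil_stellmacher}.

\begin{fact}\label{finite_facts}
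Fix positive integers $d,e$ and a prime $r$.
\begin{enumerate}
\item The finite nilpotent $d$-generated groups of exponent dividing $e$ have bounded order.
\item There are only finitely many finite simple groups of exponent dividing $e$.
\item The finite $r$-groups of exponent dividing $e$ with no elementary abelian subgroup of rank $d+1$ have bounded order.
\item If a finite elementary abelian $r$-group $A$ acts on a finite group of order prime to $r$, then the latter is generated by the elements $x$ with $|A:C_A(x)|\leqslant r$.
\item Let $F$ be finite, and let $E(F)$ be the product of its components, that is, of its subnormal quasisimple subgroups. Distinct components commute, and $F^*(F)=\Fit(F)E(F)$ contains its centralizer.
\end{enumerate}
\end{fact}

\subsection{Model theory}
In this section \uline{let $G$ be a definable group of finite dp-rank $n$}.

\subsubsection{Dp-rank}
We use the following properties of dp-rank; see \cite{kou} and \cite[Chapter 4]{simon_book}.

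\begin{fact}\label{dp_facts}
\begin{enumerate}
\item Suppose $G$ is definable over $B$ and $a\in G$. Given finitely many sequences that are mutually indiscernible over $B$, one can remove at most $n$ of them so that the rest are mutually indiscernible over $Ba$.
\item For each formula $\phi(x,y,w)$ there is $t$ such that the following do not exist: a parameter $w$, elements $a_{i,j}$ for $0\leqslant i\leqslant n$ and $j<t$, and elements $y_\eta\in G$ for $\eta:\{0,\dots,n\}\to\{0,\dots,t-1\}$, such that $\phi(a_{i,j},y_\eta,w)$ holds exactly when $j=\eta(i)$.
\item A definable set has dp-rank $0$ if and only if it is finite. Dp-rank is additive on Cartesian products, does not increase on passing to definable subsets or images, and is preserved by finite-to-one definable surjections.
\end{enumerate}
\end{fact}

\subsubsection{Chain conditions}
We need the Baldwin--Saxl theorem \cite{baldwin_saxl} for subgroups that are only relatively definable. The usual proof applies without change.

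\begin{fact}\label{baldwin_saxl}
For each formula $\phi(x,y)$ there is $d$ such that, for any subgroup $F\leqslant G$, the intersection of finitely many subgroups of $F$ of the form $F\cap\phi(G,b)$ equals the intersection of at most $d$ of them.
\end{fact}

The next lemma is a variant of the construction of definable envelopes in \cite{de_aldama}.

\begin{lemma}\label{envelope}
Let $H\leqslant G$ be countable and let $H_0$ be a normal subgroup of $H$ with $H/H_0$ locally finite. Then there is a definable abelian subgroup $V\leqslant G$ which contains $Z(H_0)$, is centralized by $H_0$, and is normalized by $H$.
\end{lemma}
\begin{proof}
Let $d$ be the constant of Fact \ref{baldwin_saxl} for centralizers. If $H_1\leqslant H$ is finitely generated, then so is its finite-index subgroup $H_1\cap H_0$. Hence $C_G(H_1\cap H_0)$ is the centralizer of a $d$-tuple. It contains $Z(H_0)$, is centralized by $H_1\cap H_0$, and is normalized by $H_1$. By compactness there is a $d$-tuple whose centralizer $C$ contains $Z(H_0)$, is centralized by $H_0$, and is normalized by $H$. Take $V=Z(C)$.
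\end{proof}

\subsubsection{Finite Morley rank}
For (1) below see \cite[Chapter 6]{tent_ziegler}. Item (2) is from \cite{reineke}, and (3) combines \cite{cherlin} and \cite{frecon}.

\begin{fact}\label{morley_facts}
\begin{enumerate}
\item If the image of a definable map has finite Morley rank and its fibers have uniformly bounded finite Morley rank, then its domain has finite Morley rank.
\item An infinite group of finite Morley rank has an infinite definable abelian subgroup.
\item A connected, centerless, non-solvable group of Morley rank at most $3$ is isomorphic to $\mathrm{PSL}_2(K)$ for an algebraically closed field $K$.
\end{enumerate}
\end{fact}

\section{Locally graded subgroups}\label{graded section}
In this section \uline{let $G$ be a definable group of finite dp-rank $n$}. We will show that a locally graded subgroup of $G$ satisfying a positive law is nilpotent-by-finite. The subgroups in question need not be definable.

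\subsection{Finite subgroups}
Fix $e>0$. In this subsection `bounded' means bounded in terms of $G$ and $e$.

\begin{lemma}\label{fitting_index}
If $F\leqslant G$ is finite of exponent dividing $e$, then $\Fit(F)$ has bounded index in $F$.
\end{lemma}
\begin{proof}
Let $d$ be the constant of Fact \ref{baldwin_saxl} for centralizers. Choose a non-central element from each component of $F$. None of the resulting centralizers contains the intersection of the others, so there are at most $d$ components. By Fact \ref{finite_facts}(2), $E(F)/Z(E(F))$ has bounded order. An automorphism of a perfect group that is trivial modulo the center is trivial, so $C_F(E(F))$ has bounded index.

Let $p\neq r$ be primes, and let $A$ be an elementary abelian $r$-subgroup of $F/C_F(O_p(F))$. By Fact \ref{finite_facts}(4), the stabilizers $C_A(x)$ of index at most $r$, for $x\in O_p(F)$, have trivial intersection. Some $d$ of them already have trivial intersection, so $A$ has rank at most $d$. By Fact \ref{finite_facts}(3), the Sylow $r$-subgroups of $F/C_F(O_p(F))$ have bounded order for all $r\neq p$. Hence this group has a normal $p$-subgroup of bounded index.

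So there is a normal subgroup $F_0\leqslant F$ of bounded index which centralizes $E(F)$ and acts on each $O_p(F)$ as a $p$-group. Then $F_0/C_{F_0}(F^*(F))$ is nilpotent. Moreover $C_{F_0}(F^*(F))\leqslant Z(F^*(F))\leqslant\Fit(F)$, and $F_0$ acts nilpotently on $\Fit(F)$. Thus $F_0$ is nilpotent.
\end{proof}

\begin{lemma}\label{random}
For each formula $\phi(x,y,w)$ and each $\varepsilon>0$ there is $b$ with the following property. Let $F\leqslant G$ be finite, let $w$ be a parameter, and let $f:F^{\times(n+1)}\to G$ be any function. For uniformly random $\bar a\in F^{\times(n+1)}$, the probability is less than $\varepsilon$ that the set $\phi(F,f(\bar a),w)$ contains $a_0,\dots,a_n$ and has fewer than $|F|/b$ elements.
\end{lemma}
\begin{proof}
Let $t$ be given by Fact \ref{dp_facts}(2), and choose $b$ with $(n+1)t^{n+2}/b<\varepsilon^{t^{n+1}}$. Suppose the event $E$ in the statement has probability at least $\varepsilon$. Choose $a_{i,j}\in F$ uniformly and independently for $i\leqslant n$ and $j<t$, and write $\bar a_\eta=(a_{i,\eta(i)})_{i\leqslant n}$. By Jensen's inequality, applied once in each coordinate, the probability that every $\bar a_\eta$ lies in $E$ is at least $\varepsilon^{t^{n+1}}$.

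If $j\neq\eta(i)$, then $a_{i,j}$ is independent of $\bar a_\eta$. So the probability that both $\bar a_\eta\in E$ and $\phi(a_{i,j},f(\bar a_\eta),w)$ hold is at most $1/b$. There are at most $(n+1)t^{n+2}$ such triples $(\eta,i,j)$. Hence, for some choice of the $a_{i,j}$, the formula $\phi(a_{i,j},f(\bar a_\eta),w)$ holds exactly when $j=\eta(i)$. This contradicts the choice of $t$.
\end{proof}

\begin{proposition}\label{jordan}
Every finite $F\leqslant G$ of exponent dividing $e$ has a nilpotent subgroup of bounded index and bounded class.
\end{proposition}
\begin{proof}
By Lemma \ref{fitting_index} we may assume $F$ is nilpotent. By Fact \ref{finite_facts}(1) there is $c=c(n,e)$ such that $\gamma_c(\langle\bar a\rangle)=1$ for all $\bar a\in F^{\times(n+1)}$. We construct normal subgroups $1=K_0\leqslant\dots\leqslant K_{c-1}$ and $F_0,\dots,F_{c-2}$ of $F$ such that:
\begin{enumerate}
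\item[(i)] $K_j=F\cap\psi_j(G,w_j)$ for some $w_j$, where the formula $\psi_j$ does not depend on $F$;
\item[(ii)] $F_j$ has bounded index and $[K_{j+1},F_j]\leqslant K_j$;
\item[(iii)] $\gamma_{c-j}(\langle\bar a\rangle)\leqslant K_j$ with probability at least $1-j/(2c)$.
\end{enumerate}
Suppose $K_j$ is given, with $j\leqslant c-2$. For $y\in F$ put $C_y=\{x\in F:[x,y]\in K_j\}$. By (i), Fact \ref{baldwin_saxl} and Lemma \ref{random} apply to these subgroups, with constants independent of $F$.

Let $y(\bar a)$ be one of the $(n+1)^{c-j-1}$ left-normed commutators of weight $c-j-1$ in $a_0,\dots,a_n$. Whenever $\gamma_{c-j}(\langle\bar a\rangle)\leqslant K_j$, the group $C_{y(\bar a)}$ contains every $a_i$. So by Lemma \ref{random} there is a bounded $b$ such that, with probability at least $1-(j+1)/(2c)$, all the groups $C_{y(\bar a)}$ have index at most $b$.

Let $F_j$ be the intersection of all $C_y$ of index at most $b$, and let $K_{j+1}=\bigcap_{x\in F_j}C_x$. Both are normal, and by Fact \ref{baldwin_saxl} both are intersections of boundedly many of the displayed terms. This gives (i) and (ii). If $C_y$ has index at most $b$ then $y\in K_{j+1}$, which gives (iii).

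By (iii), $K_{c-1}$ has index at most $2$. So $K_{c-1}\cap\bigcap_jF_j$ has bounded index, and by (ii) it is nilpotent of class less than $c$.
\end{proof}

With Fact \ref{local} this gives:

\begin{corollary}\label{loc_fin}
Every locally finite subgroup of $G$ of finite exponent is nilpotent-by-finite.
\end{corollary}

\subsection{Subgroups with a positive law}
We write abelian groups additively here, and $V[m]$ denotes the $m$-torsion of $V$.

\begin{lemma}\label{action}
Let $V\leqslant G$ be a definable abelian subgroup, and let $A\leqslant N_G(V)/C_G(V)$ be locally finite of finite exponent. Then a finite-index subgroup of $A$ acts nilpotently on $V$.
\end{lemma}
\begin{proof}
The definable group $\tilde G=V\rtimes N_G(V)/C_G(V)$ has finite dp-rank, so $A$ is nilpotent-by-finite by Corollary \ref{loc_fin}. By Fact \ref{baldwin_saxl} there is $d$ such that any finite intersection of stabilizers $C_A(v)$ is an intersection of at most $d$ of them.

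We claim that $C_A(mV)$ has finite index in $A$ for some $m>0$. Suppose not. To reach a contradiction we may replace the pair $(V,A)$ by an $\aleph_1$-saturated ultrapower, which preserves this assumption, the exponent of $A$, and the two properties just noted. By saturation $A_\infty=\bigcup_mC_A(m!V)$ has infinite index. So, by Fact \ref{finite_facts}(3), $A/A_\infty$ contains an elementary abelian $r$-group $E$ of rank $d+1$ for some prime $r$. Lift $E$ to a finite subgroup $A_0\leqslant A$, and choose $m$ such that $A_0\cap A_\infty$ acts trivially on $mV$. Then $E$ acts on $mV$, and it acts faithfully on $r^dmV$. In the group ring of $E$ we have
$$\sum_{|E:E'|=r}\ \sum_{g\in E'}g\ =\ r^d\cdot 1+\frac{r^d-1}{r-1}\sum_{g\in E}g.$$
So $r^dmV$ lies in the subgroup generated by the $v\in mV$ with $|E:C_E(v)|\leqslant r$. These stabilizers therefore have trivial intersection, and hence so do $d$ of them. This is impossible, since $E$ has rank $d+1$.

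Now let $A_1=C_A(mV)$ have finite index. It acts trivially on $V/V[m]$. The subgroup $V[m]\rtimes A_1\leqslant\tilde G$ is locally finite of finite exponent, so it has a nilpotent normal subgroup $F$ of finite index. Then $A_1\cap F$ acts trivially on $V[m]/(V[m]\cap F)$ and nilpotently on $V[m]\cap F$.
\end{proof}

\begin{theorem}\label{graded}
Every locally graded subgroup $H\leqslant G$ satisfying a positive law is nilpotent-by-finite.
\end{theorem}
\begin{proof}
By Fact \ref{local} we may assume $H$ is countable. By Fact \ref{burns_medvedev} it has a normal subgroup $H_0$, nilpotent of class $c$ say, with $H/H_0$ locally finite of finite exponent. We show by induction on $c$, for all $G$ of finite dp-rank at once, that a countable subgroup of this form is nilpotent-by-finite.

The case $c=0$ is Corollary \ref{loc_fin}. If $c>0$, take $V$ as in Lemma \ref{envelope}. The image of $H_0$ in the definable group $N_G(V)/V$ has class less than $c$, so $HV/V$ is nilpotent-by-finite. Also $H$ acts on $V$ through $H/H_0$, so by Lemma \ref{action} a finite-index subgroup of $H$ acts nilpotently on $V$. Together these give a nilpotent subgroup of finite index in $H$.
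\end{proof}

\section{A group topology}\label{topology section}
In this section \uline{let $G$ be an infinite definable group of finite dp-rank $n$}. No law is assumed. Call a subgroup of $G$ `admissible' if it is generated by an infinite definable set that is closed under conjugation; $G$ itself is an example. \uline{Fix an admissible subgroup $N$}, and add constants for the parameters defining $G$ and a generating set of $N$. Then $N$ is a normal subgroup, and it is a countable increasing union of $\varnothing$-definable sets.

\subsection{Heavy sets}
A definable set $P\subseteq N^{\times k}$ is `broad' if it contains a `grid', that is, a product $A_1\times\dots\times A_k$ of infinite sets. By compactness it is equivalent that $P$ contain products of $k$ arbitrarily large finite sets. So broadness is a type-definable condition on the parameters of $P$. By Ramsey's theorem, if a finite union of definable sets is broad then so is one of them. Write $\pi(x_1,\dots,x_k)=x_1\cdots x_k$.

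\begin{definition}
A `chart' of dimension $k$ is a broad definable set $P\subseteq N^{\times k}$ on which $\pi$ is finite-to-one. Let $k(N)$ be the largest dimension of a chart. A definable set $W\subseteq N$ is `heavy' if it contains $\pi(P)$ for some chart $P$ of dimension $k(N)$, and `light' otherwise. For heavy $W$ put
$$S(W)=\{g\in N:W\cap Wg\text{ is heavy}\},$$
and let $\mathcal{V}$ be the family of finite intersections of such sets.
\end{definition}

A broad subset of $N^{\times k}$ has dp-rank at least $k$, so $1\leqslant k(N)\leqslant n$. From now on \uline{$k=k(N)$, and charts have dimension $k$}.

\begin{remark}\label{heavy_basics}
The following are immediate from the definitions.
\begin{enumerate}
\item The light sets form an ideal. It is invariant under automorphisms of $\mathfrak{C}$, inversion, left and right translation by $N$, and conjugation by $G$.
\item Every heavy $W$ has a countable subset $W_0$ such that any definable subset of $N$ containing $W_0$ is heavy. Indeed, take the image of a countable grid in a chart.
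\item $1\in S(W)=S(W)^{-1}\subseteq W^{-1}W$, and $S(W)^g=S(W^g)$ for $g\in G$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{absorption}
Let $V\in\mathcal{V}$, and let $Y\subseteq N$ be infinite and type-definable. Then there is a definable $Y'\subseteq N$ such that $Y\cap Y'$ is infinite and $Y'Y'^{-1}\subseteq V$.
\end{lemma}
\begin{proof}
Shrinking $Y$ finitely many times, we reduce to the case $V=S(W)$ with $W=\pi(P)$ for a chart $P$. Let $A_1\times\dots\times A_k\subseteq P$ be a countable grid, and let $M$ be a small model containing the $A_i$ and parameters for $P$ and $Y$. Let $p_i$ be a non-realized global type finitely satisfiable in $A_i$, and put $p=p_1\otimes\dots\otimes p_k$. Then $p$ is $M$-invariant and concentrates on $P$. The coordinates of a realization of $p$ over a small set containing $M$ begin non-constant sequences that are mutually indiscernible over that set. In particular, every definable subset of $P$ in $p$ is broad.

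Choose $y\in Y\setminus\acl(M)$ and a Morley sequence $\bar a_1,\bar a_2,\dots$ of $p$ over $My$. Put $z_j=\pi(\bar a_j)y$. We claim that $y\notin\acl(Mz_1\dots z_m)$ for every $m$.

Otherwise take the least $m$ for which this fails, and put $B=Mz_1\dots z_{m-1}$. Then $y\notin\acl(B)$ and $\bar a_m\models p|_{By}$. The element $y$ is algebraic over $Bz_m$, and hence so is $\bar a_m$, since $P$ is a chart. So $(\bar a_m,y)$ lies in a $B$-definable set $P'\subseteq P\times N$ on which $\pi$ is finite-to-one. If $y_1,\dots,y_t$ are distinct realizations of $\tp(y/B)$, then by invariance the set $\{\bar x:(\bar x,y_j)\in P'\text{ for all }j\}$ belongs to $p$, so it is broad. Thus $P'$ is broad, contradicting the maximality of $k$. This proves the claim.

Take $m=2n+1$ and $Y'=\bigcap_{j\leqslant m}W^{-1}z_j$. Then $y\in Y\cap Y'$, so this set is infinite by the claim. Let $y',y''\in Y'$. The $mk$ coordinates of $\bar a_1,\dots,\bar a_m$ begin non-constant sequences that are mutually indiscernible over $My$. By Fact \ref{dp_facts}(1), applied twice, there is $j$ such that the $k$ sequences belonging to $\bar a_j$ are mutually indiscernible over $Myy'y''$. The set
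$$\{\bar x\in P:\pi(\bar x)y\in Wy'\cap Wy''\}$$
contains $\bar a_j$, so it contains the grid formed by these sequences. Hence $Wy'\cap Wy''$ is heavy, and $y''y'^{-1}\in S(W)$.
\end{proof}

\subsection{Heavy sets define a topology}
\begin{lemma}\label{weil}
For every heavy $W$ there are a heavy $X\subseteq W$ and $V\in\mathcal{V}$ such that $Xg\setminus W$ is light for all $g\in V$.
\end{lemma}
\begin{proof}
Suppose $W$ is a counterexample. Given heavy sets $X_1,\dots,X_t\subseteq W$, we will find $g\in N$ such that all the sets $X_ig\cap W$ and $X_ig\setminus W$ are heavy.

Suppose inductively that $X_ig\cap W$ is heavy for all $i$ and that $X_ig\setminus W$ is heavy for $i<j$; for $j=1$ we take $g=1$. Let $V$ be the intersection of $S(Z)$ over these finitely many heavy sets $Z$. Since $W$ is a counterexample, there is $h\in V$ such that $(X_jg\cap W)h\setminus W$ is heavy. Each $Z\cap Zh$ is heavy too. So $gh$ has the same properties as $g$, and in addition $X_jgh\setminus W$ is heavy.

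Thus any finitely many heavy subsets of $W$ can be simultaneously split into two heavy pieces by a set $Wg^{-1}$. Iterating, the formula $xy\in W$ has the independence property, a contradiction.
\end{proof}

\begin{proposition}\label{topology}
$\mathcal{V}$ is a basis of neighborhoods of $1$ for a non-discrete group topology on $G$. Every neighborhood of $1$ contains a heavy set, and the definable sets $W^{-1}W$, for $W$ heavy, also form a basis of neighborhoods of $1$.
\end{proposition}
\begin{proof}
Let $W,X,V$ be as in Lemma \ref{weil}. For $g,h\in V$ the set $Wg^{-1}\cap Wh^{-1}$ contains all but a light part of $X$, so $g^{-1}h\in S(W)$. Thus $V^{-1}V\subseteq S(W)$. As $\mathcal{V}$ is closed under finite intersections and conjugation, it defines a group topology.

Given $V\in\mathcal{V}$, choose $V_1\in\mathcal{V}$ with $V_1^k\subseteq V$. Let $P$ be a chart containing a countable grid $A_1\times\dots\times A_k$. For $i=1,\dots,k$ in turn we replace $A_i$ and choose $b_i\in A_i$, as follows. Put $c_i=b_1\cdots b_{i-1}$. The set
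$$Y=\{y:A_1\times\dots\times A_{i-1}\times\{y\}\times A_{i+1}\times\dots\times A_k\subseteq P\}$$
is infinite and type-definable. By Lemma \ref{absorption} there is a definable $Y_i$ with $Y\cap Y_i$ infinite and $Y_iY_i^{-1}\subseteq V_1^{c_i}$. Replace $A_i$ by a countably infinite subset of $Y\cap Y_i$, and pick $b_i$ in it. At the end $P'=P\cap\prod_iY_i$ is a chart, and for $\bar y\in P'$ we have
$$\pi(\bar y)\pi(\bar b)^{-1}=\prod_{i=1}^kc_i(y_ib_i^{-1})c_i^{-1}\in V_1^k.$$
So $V$ contains the heavy set $\pi(P')\pi(\bar b)^{-1}$. In particular the topology is not discrete. Finally, each $W^{-1}W$ contains $S(W)$, and if $W\subseteq V$ then $W^{-1}W\subseteq V^{-1}V$.
\end{proof}

We call this the `$N$-topology'. It is invariant under automorphisms of $\mathfrak{C}$, and any subgroup containing a heavy set is open in it.

\subsection{The non-Hausdorff case}
\begin{theorem}\label{dichotomy}
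Suppose that every non-trivial conjugacy class of $G$ is infinite, and choose the admissible subgroup $N$ with $k(N)$ least. Then either the $N$-topology is Hausdorff, or $G$ has an infinite connected definable normal subgroup of Morley rank at most $n$.
\end{theorem}
\begin{proof}
Let $H$ be the intersection of all neighborhoods of $1$, a normal subgroup of $G$ contained in $N$. Suppose $1\neq g\in H$. The subgroup generated by $g^G$ is admissible and lies in $H$, so by minimality of $k(N)$ it contains a heavy set $W$. Then $H\subseteq W^{-1}W\subseteq H$, so $H$ is definable and infinite.

For any heavy $X$ and $h\in H$, the set $Z=X\setminus Xh$ is light. Indeed $Z\cap Zh=\varnothing$, whereas if $Z$ were heavy we would have $h\in S(Z)$.

Now let $X\subseteq H$ be heavy, and let $W_0\subseteq X^{-1}$ be as in Remark \ref{heavy_basics}(2). For $h\in H$ the light set $X^{-1}\setminus X^{-1}h$ cannot contain $W_0$, so $h\in XW_0$. By compactness,
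\begin{equation}\tag{$\ast$}
H=XF\quad\text{for some finite }F\subseteq H.
\end{equation}
If $X'\subseteq H$ is also heavy, then $X'\cap Xf$ is heavy for some $f\in F$. Since $Xf\setminus X$ is light, $X'\cap X$ is heavy. So finite intersections of heavy subsets of $H$ are heavy. In particular $H$ is connected.

Take a chart $P$ with $\pi(P)\subseteq H$, and let $l$ bound the size of the fibers of $\pi$ on $P$. The images of $l+1$ pairwise disjoint broad subsets of $P$ would have a common point, so there are no such subsets. Shrinking $P$, we may therefore assume that it has no two disjoint broad definable subsets. Then for each definable $D\subseteq P$ exactly one of $D$ and $P\setminus D$ is broad. It follows that broadness of subsets of $P$ is a definable condition on the parameters, and that it is preserved by finite intersections.

Let $P_i(y)$ be the set of $\bar x\in P$ that stay in $P$ when their $i$-th coordinate is replaced by $y$. Let $Y_i$ be the definable set of $y$ for which $P_i(y)$ is broad. Any grid in $P$ lies in $\prod_iY_i$. Suppose $Z\subseteq Y_i$ is infinite and definable. For $y_1,\dots,y_t\in Z$ the set $\bigcap_jP_i(y_j)$ contains a grid, and replacing the $i$-th factor of that grid by $\{y_1,\dots,y_t\}$ gives a subset of $P$. So $\{\bar x\in P:x_i\in Z\}$ is broad. Hence $Y_i$ has no two disjoint infinite definable subsets, which means that it is strongly minimal.

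The set $X=\pi(P\cap\prod_iY_i)$ is thus heavy and of Morley rank at most $k$. By ($\ast$), $H$ has Morley rank at most $k\leqslant n$.
\end{proof}

\section{Infinitesimals}\label{infinitesimal section}
We keep the assumptions of Section \ref{topology section}, and $G$ carries the $N$-topology. \uline{Fix a small $\aleph_1$-saturated model $M$, and let $J$ be the intersection of the $M$-definable neighborhoods of $1$.}

Heaviness and the topology are invariant under automorphisms. So if an assertion about them, with countably many parameters from $M$, has a countable tuple of witnesses, then it has one in $M$. We refer to this as `saturation'. By saturation and Proposition \ref{topology}, $J$ is an infinite type-definable subgroup of $N$, normalized by $G(M)$. By saturation and Remark \ref{heavy_basics}(2), if $X$ is heavy and $M$-definable then no light set contains $X(M)$.

\subsection{A translation-invariant type}
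\begin{lemma}\label{flat}
Let $\mathcal{C}$ be an automorphism-invariant class of non-empty definable subsets of $G^{\times m}$. Let $X\in\mathcal{C}$ be $M$-definable, and let $D\subseteq G^{\times m}$ be definable over $\mathfrak{C}$. Then there is an $M$-definable $X'\subseteq X$ in $\mathcal{C}$ such that $X'\cap D$ and $X'\setminus D$ are not both in $\mathcal{C}$.
\end{lemma}
\begin{proof}
Suppose not, and let $D$ be defined by $\phi(x,d)$. Given finitely many $M$-definable subsets of $X$ in $\mathcal{C}$, the set $D$ splits each of them into two members of $\mathcal{C}$. By saturation, so does $\phi(x,d')$ for some $d'\in M$. The pieces are again $M$-definable, so we can iterate, and $\phi$ has the independence property.
\end{proof}

\begin{lemma}\label{invariant_type}
There is a global type $q$, concentrated on $J$ and finitely satisfiable in $G(M)$, such that $uq=qu=q$ for all $u\in J$.
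\end{lemma}
\begin{proof}
For definable $D\subseteq G$ and $u\in J$, let $E(D,u)$ be the set of $x\in G$ such that $x\in D\leftrightarrow xu\in D$. We claim that every $M$-definable heavy $X$ has an $M$-definable heavy subset $X''$ with $X''\setminus E(D,u)$ light.

Apply Lemma \ref{flat} to the class of heavy sets. After possibly replacing $D$ by its complement, we get an $M$-definable heavy $X'\subseteq X$ with $X'\setminus D$ light. By Lemma \ref{weil} and saturation, there are an $M$-definable heavy $X''\subseteq X'$ and an $M$-definable neighborhood $U$ of $1$ such that $X''g\setminus X'$ is light for all $g\in U$. As $u\in U$, both $X''\setminus D$ and $X''u\setminus D$ are light. This proves the claim.

Applying the claim finitely many times, we see that any finite intersection of sets $E(D,u)$ meets $U(M)$, for every $M$-definable neighborhood $U$ of $1$. So there is an ultrafilter on $G(M)$ containing the traces of all these sets and neighborhoods. Its average type $q_0$ concentrates on $J$ and satisfies $q_0u=q_0$ for $u\in J$. Let $q$ be the type of $h^{-1}h'$, where $(h,h')$ is a Morley sequence of $q_0$. Since $uh^{-1}h'=(hu^{-1})^{-1}h'$, the type $q$ is invariant on both sides.
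\end{proof}

\uline{Fix such a type $q$.} We use its invariance in the following form. Let $(h_j)$ be a Morley sequence of $q$ over $B\supseteq M$, and let $u\in J$ be definable over $Bh_{<j}$. Then replacing $h_j$ by $uh_j$ or by $h_ju$ gives another Morley sequence over $B$.

\subsection{Commutators}\label{commutator section}
For $x\in J$ let $L_x$ be the subgroup generated by $\{[x,u]:u\in J\}$. It is normal in $J$, and it is the least normal subgroup modulo which $x$ is central. Note that the conjugacy classes $x^J$ commute with one another as sets.

\begin{lemma}\label{stabilizer}
Let $x_0,\dots,x_n\in J$, let $B$ be a small set containing $M$ and the $x_j$, and let $\Delta$ be the group generated by the $G(M)$-conjugates of the $x_j$. Then there are $i\leqslant n$ and $z\in\big(\prod_{j\neq i}x_j^J\big)x_i$ such that $\tp(z/B)$ is finitely satisfiable in $\Delta$ and
$$zy\equiv_Bz\quad\text{for all }y\in\langle[x_i,u]:u\in J\cap B\rangle.$$
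\end{lemma}
\begin{proof}
Let $I_0+\dots+I_n$ be a Morley sequence of $q$ over $B$, with each $I_j$ indexed by $\mathbb{Z}$, and choose $h_j\in I_j$. By Fact \ref{dp_facts}(1), some $I_i$ is indiscernible over $B$ together with the element $x_0^{h_0}\cdots x_n^{h_n}$. Write $x=x_i$ and $h=h_i$, let $h^-$ and $h^+$ be the neighbors of $h$ in $I_i$, and put
$$\alpha=\prod_{j<i}x_j^{h_j},\qquad\beta=\prod_{j>i}x_j^{h_j}.$$
The sequence $I_i$ is indiscernible over $(B,\alpha x^h\beta)$ and also over $(B,\alpha,\beta)$. Therefore
$$(\alpha x^h\beta,h,h^+)\equiv_B(\alpha x^h\beta,h^-,h)\equiv_B(\alpha x^{h^+}\beta,h,h^+),$$
so $\alpha x^h\beta\equiv_{Bhh^+}\alpha x^{h^+}\beta$.

Let $u\in J\cap B$. The last equivalence is a property of the type over $B$ of the Morley sequence $(h_{<i},h,h^+,h_{>i})$. So it still holds with $h$ replaced by $uh$. Since $h$ and $uh$ are interdefinable over $B$, comparing the two equivalences gives
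$$\alpha x^{uh}\beta\equiv_{Bh}\alpha x^h\beta.$$
Next put $v=(x^{uh})^{-1}$, so that $x^{uh}\beta=\beta^vx^{uh}$. The element $v$ lies in $J$ and is definable over $Bh$. So $(h_jv)_{j>i}$ and $(h_j)_{j>i}$ have the same type over $Bh_{\leqslant i}$, and hence $\beta^v\equiv_{Bh\alpha}\beta$. Thus $\alpha x^{uh}\beta\equiv_{Bh}\alpha\beta x^{uh}$. The same holds with $1$ in place of $u$, and we conclude that
$$\alpha\beta x^{uh}\equiv_{Bh}\alpha\beta x^h.$$
Put $z=(\alpha\beta)^{h^{-1}}x$. Conjugating by $h^{-1}$ gives $z[x,u]\equiv_Bz$. The elements $y$ definable over $B$ with $zy\equiv_Bz$ form a group, which yields the invariance in the statement. Finally $z=\big(\prod_{j\neq i}x_j^{h_jh^{-1}}\big)x_i$, and $\tp(h_0,\dots,h_n/B)$ is finitely satisfiable in $G(M)$. So $\tp(z/B)$ is finitely satisfiable in $\Delta$.
\end{proof}

\begin{corollary}\label{breadth}
For any $x_0,\dots,x_n\in J$ there is $i$ with $L_{x_i}\leqslant\prod_{j\neq i}L_{x_j}$.
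\end{corollary}
\begin{proof}
Put $K_i=\prod_{j\neq i}L_{x_j}$. If the conclusion fails, choose $u_i\in J$ with $[x_i,u_i]\notin K_i$ for each $i$, and apply Lemma \ref{stabilizer} with $B$ containing all the $u_i$. The set $\big(\prod_{j\neq i}x_j^J\big)x_i$ is $B$-invariant, so it contains both $z$ and $z[x_i,u_i]$. But it lies in a single coset of $K_i$, a contradiction.
\end{proof}

Call a proper normal subgroup $C$ of $J$ `prime' if, for normal subgroups $A,A'$ of $J$, the inclusion $[A,A']\leqslant C$ implies $A\leqslant C$ or $A'\leqslant C$. If $C$ is prime, then a finite intersection of normal subgroups not contained in $C$ is not contained in $C$. Also $J/C$ has trivial center, so $L_x\leqslant C$ if and only if $x\in C$.

\begin{corollary}\label{primes}
A family of pairwise incomparable prime subgroups of $J$ has at most $n$ members.
\end{corollary}
\begin{proof}
Given $C_0,\dots,C_n$, choose $x_i\in\bigcap_{j\neq i}C_j\setminus C_i$. Then $C_i$ contains $L_{x_j}$ for all $j\neq i$ but does not contain $L_{x_i}$. This contradicts Corollary \ref{breadth}.
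\end{proof}

\subsection{Infinitesimal subgroups are not perfect}
In this subsection \uline{assume that the $N$-topology is Hausdorff}. In a Lie group, $[s,u]$ is much smaller than $s$ when $u$ is close to $1$. The next result is an abstract form of this.

\begin{proposition}\label{nakayama}
There is no $s\in J\setminus\{1\}$ such that $s^a\in L_s$ for all $a\in G(M)$.
\end{proposition}
\begin{proof}
Suppose $s$ is such an element. Put $L=L_s$ and $\Delta=\langle s^a:a\in G(M)\rangle$, so that $\Delta\leqslant L$. For every $a\in G(M)$ we have $L^a=L_{s^a}\leqslant L$. Applying this also to $a^{-1}$ gives $L_{s^a}=L$. Let $m=2n+2$, and consider the continuous map
$$\Phi:G^{\times m}\to G,\qquad\Phi(g_1,\dots,g_m)=s^{g_1}\cdots s^{g_m}.$$
We claim that, for every $\bar a\in G(M)^{\times m}$, the map $\Phi$ takes both of the values $1$ and $s$ on $\bar aJ^{\times m}$.

The image of that set is $\Sigma\Sigma'$, where
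$$\Sigma=\prod_{j\leqslant n+1}(s^{a_j})^J,\qquad\Sigma'=\prod_{j>n+1}(s^{a_j})^J.$$
These are $Ms$-invariant subsets of $L$. We apply Lemma \ref{stabilizer} to each of them. Since all the groups $L_{s^{a_j}}$ equal $L$, by enlarging $B$ we can make the resulting element invariant under any prescribed small subset of $L$. First choose $z'\in\Sigma'$ with $z'f\equiv_{Ms}z'$ for all $f\in\Delta$. Then choose $z\in\Sigma$ such that $zz'^{-1}\equiv_{Ms}z$ and $\tp(z/Msz')$ is finitely satisfiable in $\Delta$.

Let $\phi\in\tp(z/Ms)$. Then $\phi(zz'^{-1})$ holds, so $\phi(fz'^{-1})$ holds for some $f\in\Delta$. As $fz'^{-1}=(z'f^{-1})^{-1}\equiv_{Ms}z'^{-1}$, also $\phi(z'^{-1})$ holds. Hence $z'^{-1}\equiv_{Ms}z$, and so $z'^{-1}\in\Sigma$. Both $z'$ and $z's$ lie in $\Sigma'$, so $1,s\in\Sigma\Sigma'$. This proves the claim.

Let $U_0$ be a definable neighborhood of $1$ that is disjoint from some neighborhood of $s$, and put $D=\Phi^{-1}(U_0)$. Let $\mathcal{C}$ be the class of definable subsets of $G^{\times m}$ with non-empty interior, and let $X'\in\mathcal{C}$ be $M$-definable. By saturation there are $\bar a\in G(M)^{\times m}$ and an $M$-definable neighborhood $U$ of $1$ with $\bar a(U^2)^{\times m}\subseteq X'$. So $\bar aJ^{\times m}$ lies in the interior of $X'$. By the claim and the continuity of $\Phi$, both $X'\cap D$ and $X'\setminus D$ have non-empty interior. This contradicts Lemma \ref{flat}.
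\end{proof}

\begin{theorem}\label{zassenhaus}
If $G$ satisfies a positive law, then $J$ has no non-trivial finitely generated perfect subgroup.
\end{theorem}
\begin{proof}
Suppose it has one. Taking the normal closure, we get a non-trivial perfect normal subgroup $K$ of $J$ which is the normal closure of a finite set. We first study an arbitrary subgroup $K$ of this kind.

Among the proper subgroups of $K$ that are normal in $J$, each lies in a maximal one. Let $K_\lambda$ be the maximal ones, and put $C_\lambda=C_J(K/K_\lambda)$. Since $K$ is perfect, $K\not\leqslant C_\lambda$, and hence $C_\lambda\cap K=K_\lambda$. In particular the $C_\lambda$ are pairwise incomparable. If $A$ is normal in $J$ and $A\not\leqslant C_\lambda$, then $[A,K]\not\leqslant K_\lambda$, so $K=[A,K]K_\lambda\leqslant AC_\lambda$. If $A,A'$ are two such subgroups, then $K=[K,K]\leqslant[A,A']C_\lambda$. So $C_\lambda$ is prime. By Corollary \ref{primes} there are only finitely many of these subgroups, say $C_1,\dots,C_t$.

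If a normal subgroup $A$ of $J$ is contained in no $C_\lambda$, then $[A,K]$ is contained in no $K_\lambda$, so $K=[A,K]\leqslant A$. Thus:
\begin{equation}\tag{$\dagger$}
K\text{ is the least normal subgroup of $J$ contained in none of }C_1,\dots,C_t.
\end{equation}
By Lemma \ref{no_shift}, distinct $G(M)$-conjugates of $C_\lambda$ are incomparable. They are prime, so there are finitely many of them. By ($\dagger$), $K$ has only finitely many $G(M)$-conjugates. Their product is again perfect and the normal closure of a finite set. Replacing $K$ by this product, we may assume that $G(M)$ normalizes $K$.

For each $\lambda$ choose $s_\lambda\in K\cap\bigcap_{\mu\neq\lambda}C_\mu$ outside $C_\lambda$, and put $s=s_1\cdots s_t\in K$. Then $s$ lies in no $C_\lambda$, so $L_s$ is contained in no $C_\lambda$. By ($\dagger$), $K\leqslant L_s$. So $s\neq 1$ and $s^a\in L_s$ for all $a\in G(M)$, contradicting Proposition \ref{nakayama}.
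\end{proof}

\section{Positive laws}\label{law section}
In this section \uline{let $G$ be a definable group of finite dp-rank $n$}.

\subsection{Open centralizers}
Theorem \ref{zassenhaus} concerns subgroups near $1$. The next lemma, which needs no law, lets us pass to a normal subgroup of $G$.

\begin{lemma}\label{quasicenter}
Let $N$ be admissible, and let $Q$ be the set of $x\in N$ for which $C_G(x)$ is open in the $N$-topology. Then $Q$ is a locally graded normal subgroup of $G$.
\end{lemma}
\begin{proof}
Clearly $Q$ is a normal subgroup. We show that every perfect subgroup $\Pi=\langle x_1,\dots,x_t\rangle$ of $Q$ is finite. The definable subgroup $Z=C_G(\Pi)$ is open. Put $C=C_G(Z)$, so that $\Pi\leqslant C$ and $Z\cap C\leqslant Z(C)$.

Suppose the definable set $O=\{\bar x^g:g\in C\}\subseteq N^{\times t}$ is infinite. We shrink it one coordinate at a time, keeping it infinite and definable, until each coordinate lies in a single right coset of $Z$. If the projection to the coordinate is finite, pass to an infinite fiber; if it is infinite, apply Lemma \ref{absorption} to it.

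We obtain $g,h\in C$ with $\bar x^g\neq\bar x^h$ and $x_j^g(x_j^h)^{-1}\in Z\cap C$ for all $j$. Conjugation by $g$ and by $h$ give two homomorphisms $\Pi\to C$ that agree modulo $Z(C)$. They therefore agree on $[\Pi,\Pi]=\Pi$, a contradiction.

So $O$ is finite, and hence $Z(\Pi)$ has finite index in $\Pi$. By Schur's theorem $\Pi=[\Pi,\Pi]$ is finite.
\end{proof}

\begin{proposition}\label{semisimple}
Suppose $G$ is infinite, satisfies a positive law, and has no non-trivial locally graded normal subgroup. Then $G$ has an infinite connected definable normal subgroup of Morley rank at most $n$.
\end{proposition}
\begin{proof}
The elements with finite conjugacy class form a normal subgroup whose finitely generated subgroups are central-by-finite. It is locally graded, hence trivial. So Theorem \ref{dichotomy} applies, and it suffices to show that the $N$-topology there is not Hausdorff.

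Suppose it is Hausdorff. By Theorem \ref{zassenhaus}, $J$ is locally graded, so by Theorem \ref{graded} it is nilpotent-by-finite. As $J$ is infinite, some $z\in J\setminus\{1\}$ centralizes a finite-index subgroup of $J$. By compactness, finitely many cosets $C_G(z)u$ with $u\in J$ cover a neighborhood of $1$. So $C_G(z)$ contains a heavy set, and is open. Then $z$ is a non-trivial element of the group $Q$ from Lemma \ref{quasicenter}, a contradiction.
\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{main}
If $G$ satisfies a positive law, then $\Fit(G)$ is definable and nilpotent, and $G/\Fit(G)$ has finite Morley rank.
\end{theorem}
\begin{proof}
Let $R(G)$ be the product of the nilpotent-by-finite normal subgroups of $G$. It is locally nilpotent-by-finite, hence locally graded, hence nilpotent-by-finite by Theorem \ref{graded}. By the same theorem it contains every locally graded normal subgroup. So $G/R(G)$ has no non-trivial locally graded normal subgroup.

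The group $\Fit(G)$ is the largest nilpotent normal subgroup of $R(G)$. So it has finite index in $R(G)$ and is nilpotent, of class $c$ say. An element $x$ lies in it if and only if $[x^{g_0},\dots,x^{g_c}]=1$ for all $g_0,\dots,g_c\in G$. Thus $\Fit(G)$ and $R(G)$ are definable. It remains to show that $G$ has finite Morley rank when $R(G)=1$, and we do this by induction on $n$.

We may assume $G$ is infinite. Let $H$ be given by Proposition \ref{semisimple}, and put $C=C_G(H)$. Then $H\cap C=Z(H)=1$, so $H\times C$ embeds definably in $G$, and $C$ has dp-rank less than $n$. Also $R(C)$ is normal in $G$, so it is trivial. By induction $C$ has finite Morley rank.

By Fact \ref{baldwin_saxl} there is $d$ such that the centralizer in $G$ of any finite subset of $H$ is the centralizer of a tuple in $H^{\times d}$. An infinite descending chain of such centralizers would give an instance of the order property on $H^{\times d}$. That is impossible, since $H^{\times d}$ has finite Morley rank. So $C=C_G(\bar h)$ for some $\bar h\in H^{\times d}$, and the map $g\mapsto\bar h^g$ from $G$ to $H^{\times d}$ has the cosets of $C$ as its fibers. By Fact \ref{morley_facts}(1), $G$ has finite Morley rank.
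\end{proof}

The formula above defines the Fitting subgroup in every model, so Theorem \ref{main} needs no saturation hypothesis.

\begin{corollary}\label{low_rank}
Suppose $G$ satisfies a positive law $u=v$. Then $G$ is nilpotent-by-finite in each of the following cases:
\begin{enumerate}
\item $G$ has dp-rank at most $3$;
\item $T$ is distal;
\item every group of finite Morley rank satisfying $u=v$ is nilpotent-by-finite.
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose $\bar G=G/R(G)$ is infinite. It has finite Morley rank and no non-trivial locally graded normal subgroup, which rules out (3). It contains a strongly minimal set, and so a non-constant totally indiscernible sequence. A distal theory has no such sequence, even in an imaginary sort \cite{simon_distality}, which rules out (2). In case (1), Proposition \ref{semisimple} gives an infinite connected normal subgroup $H$ of $\bar G$ of Morley rank at most $3$. It is centerless and non-solvable, so $H\cong\mathrm{PSL}_2(K)$ by Fact \ref{morley_facts}(3). But then $H$ is linear, hence locally graded, a contradiction.
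\end{proof}

Groups of finite Morley rank have finite dp-rank. So by (3), for each positive law, virtual nilpotence holds for all groups of finite dp-rank with that law if and only if it holds for those of finite Morley rank.

\subsection{Groups without a law}
\begin{theorem}\label{abelian}
If $G$ is infinite, then it has an infinite definable abelian subgroup.
\end{theorem}
\begin{proof}
If some $g\in G$ has infinite order, take $Z(C_G(g))$. Otherwise $G$ has finite exponent by compactness, so Theorem \ref{main} applies. If $\Fit(G)$ is finite, then $G$ has finite Morley rank and we use Fact \ref{morley_facts}(2). If $\Fit(G)$ is infinite, then a maximal abelian normal subgroup of it is self-centralizing, hence infinite. Apply Lemma \ref{envelope} with $H=H_0$ a countably infinite subgroup of this abelian group.
\end{proof}

\begin{theorem}\label{simple}
Suppose $G$ is non-abelian and definably simple. Then either $G$ has finite Morley rank, or it has a non-discrete Hausdorff group topology in which $1$ has a basis of definable neighborhoods. If $T$ is stable, then $G$ has finite Morley rank.
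\end{theorem}
\begin{proof}
We may assume $G$ is infinite. The centralizer of a finite conjugacy class is a definable normal subgroup of finite index, so the class is central and hence trivial. The first statement now follows from Theorem \ref{dichotomy} and Proposition \ref{topology}.

Suppose $T$ is stable and the $N$-topology is Hausdorff. Then $J$ is a proper type-definable subgroup of $G$. In a stable theory, type-definable subgroups are intersections of definable subgroups, and any intersection of uniformly definable subgroups is a finite subintersection \cite{poizat}. So $J$ lies in a proper definable subgroup $H$, which is open by compactness. The intersection of the conjugates of $H$ is a finite intersection, so it is definable and open. It is thus an infinite proper definable normal subgroup of $G$, a contradiction.
\end{proof}

\end{document}
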